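\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\begin{center}
{\LARGE\bf Every interpolating sequence for the Paley-Wiener space is contained in a complete one}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1ex}

\noindent
\begin{small}
We show that every unconditional basic sequence of exponentials in $L^2(-\pi,\pi)$ can be completed to an unconditional basis of exponentials, with constants depending only on those of the given sequence. By an example of Seip the new frequencies cannot always be kept in a horizontal strip. The theorem extends to vector exponentials, and it fails for a union of three intervals.
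\end{small}
\vspace{1ex}

\noindent
Subject Classification (MSC 2020): 42C15, 42A65, 30E05, 47B35

\section{Interpolating sequences and unconditional bases of exponentials}

We write $PW$ for the space of entire functions of exponential type at most $\pi$ that are square integrable on $\R$. Unit vectors $e_n$ in a Hilbert space form a \emph{Riesz sequence with constant $A$} if
\[
A^{-1}\sum|c_n|^2\le\Big\|\sum c_ne_n\Big\|^2\le A\sum|c_n|^2
\]
for all finite sums. A complete Riesz sequence is a \emph{Riesz basis}. We call $\Lambda\subset\C$ an \emph{interpolating sequence with constant $A$} if the functions $e^{i\lambda t}$, $\lambda\in\Lambda$, normalized in $L^2(-\pi,\pi)$, form a Riesz sequence with this constant. It is a \emph{complete interpolating sequence} if they form a Riesz basis.

Thus the exponentials are required to be an unconditional basis of their span, or of the whole space. Equivalently, the map
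\begin{equation}\label{restr}
F\mapsto\big\{F(\lambda)\,e^{-\pi|\Im\lambda|}(1+|\Im\lambda|)^{1/2}\big\}_{\lambda\in\Lambda}
\end{equation}
is bounded from $PW$ onto $l^2(\Lambda)$, and in the second case also injective.

Complete interpolating sequences were described by Pavlov \cite{pav} and, without restrictions on the imaginary parts, by Nikolskii and Minkin \cite{hnp}, \cite{min}. We quote the result in the form given by Lyubarskii and Seip \cite{ls}.

\begin{thm}\label{pavlov}
A sequence $\Lambda\subset\C$ is a complete interpolating sequence if and only if
\begin{enumerate}
\item it is separated, and its parts in the upper and in the lower half-plane satisfy the Carleson condition,
\item $F(z)=\lim_{R\to\infty}\prod_{|\lambda|<R}(1-z/\lambda)$ is an entire function of exponential type $\pi$ (the factor for $\lambda=0$ being $z$),
\item the weight $|F(x)|^2/\dist(x,\Lambda)^2$ satisfies the Muckenhoupt condition $(A_2)$ on $\R$.
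\end{enumerate}
\end{thm}

In the real case Semmler \cite{sem} went further and parameterized these sequences by the critical values of $F$, which are subject only to a discrete Muckenhoupt condition. It is natural to ask whether the theory of complete interpolating sequences accounts for all interpolating sequences:
\begin{quote}
\emph{Is every interpolating sequence contained in a complete one?}
\end{quote}
This question belongs to the circle of problems around the work of Hru\v{s}\v{c}\"ev, Nikolskii and Pavlov \cite{hnp}. The answer is known to be positive for Carleson sequences with $\Im\lambda_n\to\infty$ (Vasyunin, see \cite{hnp}). For real sequences Seip \cite{seip} proved the following.

\begin{thm}\label{seip}
A separated real sequence of upper uniform density less than $1$ is contained in a real complete interpolating sequence. The sequence $\{\pm(n+\sqrt n)\}_{n>1}$ is interpolating, but no complete interpolating sequence in a horizontal strip contains it.
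\end{thm}

The strip is implicit when the exponentials are not normalized, and Seip's example is often quoted without it as a negative answer. Nakamura \cite{nak} then asked whether one can at least reach a complete and minimal system. Belov \cite{bel} proved this for every incomplete system, and raised the question of how much regularity can be preserved.

Our aim is to show that the answer to the question above is positive, without any hypothesis on $\Lambda$. The obstruction in Theorem \ref{seip} is thus caused by the strip alone. The main result is Theorem \ref{main} in Section \ref{sec3}. Section \ref{sec4} extends it to vector exponentials and model spaces, and Section \ref{sec5} shows that it fails for a disconnected set. We first collect the function theory that is needed.

\section{Model spaces and Blaschke products}

Everything in this section holds both in the disc $\D$ and in the upper half-plane $\C_+$. Let $\rho$ be the pseudo-hyperbolic distance and $\kappa_z$ the normalized reproducing kernel of $H^2$, so that $|\langle\kappa_z,\kappa_w\rangle|^2=1-\rho(z,w)^2$. For a sequence $Z$, repetitions allowed, $b_Z$ is its Blaschke product and
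\[
\cC(Z):=\sup_z\sum_{\zeta\in Z}\big(1-\rho(z,\zeta)^2\big).
\]
We use the following classical facts, see \cite[Ch.~VI, VII]{gar} and \cite{nik}.
\begin{enumerate}
\item[(a)] In $\D$, $\cC(Z)$ is comparable to the Carleson norm of the measure $\sum(1-|\zeta|^2)\delta_\zeta$. If $\cC(Z)\le C$, then $Z$ is a union of at most $p(C)$ sequences that are $\frac12$-separated with respect to $\rho$.
\item[(b)] Let $\cC(Z)\le C$ and let $Z$ be $\delta$-separated with respect to $\rho$. Then all bounded data on $Z$ can be interpolated in $H^\infty$, the kernels $\kappa_\zeta$ form a Riesz basis of $H^2\ominus b_ZH^2$, and $|b_Z|\ge c(\gamma)>0$ on $\{\rho(z,Z)\ge\gamma\}$. The constants depend on $Z$ only through $C$ and $\delta$.
\end{enumerate}

From now on $L^2$, $H^2$ and $H^2_-:=L^2\ominus H^2$ consist of $\C^N$-valued functions, and $P_\pm$ are the projections onto $H^2$ and $H^2_-$. For the main theorem only $N=1$ is needed. By $H^\infty_N$ we denote the bounded analytic $N\times N$ matrix functions. Such a function $B$ is \emph{inner} if its boundary values are unitary, and then $K_B:=H^2\ominus BH^2$. We write $T_\varphi h=P_+(\varphi h)$. The theorem of Nehari and Page \cite{pel} states:
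\begin{enumerate}
\item[(c)] For a bounded matrix function $\varphi$ there is $H\in H^\infty_N$ such that $\|\varphi-H\|_\infty$ equals the norm of the operator $h\mapsto P_-(\varphi h)$ on $H^2$.
\end{enumerate}

Let $\Theta$ be a non-constant scalar inner function and $P$ the orthogonal projection of $L^2$ onto $K_\Theta=H^2\ominus\Theta H^2$. For a unit vector $v\in\C^N$ we have $\|P(\kappa_\lambda v)\|^2=1-|\Theta(\lambda)|^2$. We put
\[
k(\lambda,v):=P(\kappa_\lambda v)/\|P(\kappa_\lambda v)\|.
\]

\begin{lem}\label{kernels}
If $\{k(\lambda_n,v_n)\}$ is a Riesz sequence with constant $A$, then so is $\{\kappa_{\lambda_n}v_n\}$, and $\cC(\{\lambda_n\})\le NA$.
\end{lem}
\begin{proof}
Let $x=\sum c_n\kappa_{\lambda_n}v_n$. Since $H^2=\bigoplus_{j\ge0}\Theta^jK_\Theta$ and $T_{\bar\Theta}\kappa_\lambda=\overline{\Theta(\lambda)}\kappa_\lambda$,
\[
\|x\|^2=\sum_{j\ge0}\|PT_{\bar\Theta}^jx\|^2=\sum_{j\ge0}\Big\|\sum_nc_n\overline{\Theta(\lambda_n)}^{\,j}(1-|\Theta(\lambda_n)|^2)^{1/2}k(\lambda_n,v_n)\Big\|^2 .
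\]
Apply the Riesz inequalities to each term and sum the geometric series. For the last assertion, test the resulting Bessel inequality on $\kappa_ze_1,\dots,\kappa_ze_N$, where $\{e_j\}$ is the standard basis of $\C^N$, and add.
\end{proof}

\section{Completion of interpolating sequences}\label{sec3}

We begin with the idea. Suppose that $\Lambda$ is interpolating and lies in a half-plane $\{\Im z\ge\varepsilon\}$, $\varepsilon>0$. By the method of \cite{hnp} there is $H\in H^\infty$ with $\|e^{2\pi iz}-b_\Lambda H\|_\infty<1$, and the zeros of $H$ are the obvious candidates for the missing frequencies. However, they may form arbitrarily large clusters, and $H$ may have a singular factor. We therefore have to perturb $H$.

This is related to the problem of Garnett and Jones on approximation by interpolating Blaschke products; see \cite{ms}, \cite{gn}, \cite{hn}, \cite{ns} for results on it. We need less, because invertible factors do no harm here. A small perturbation can remove clusters at any sparse family of places, but doing so may create clusters elsewhere. We deal with this circularity by a fixed point theorem.

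\begin{thm}\label{main}
Let $\Lambda\subset\C$ be an interpolating sequence with constant $A$, and let $h\in\R$. Then there is a sequence $M\subset\{\Im z>h\}$, disjoint from $\Lambda$, such that $\Lambda\cup M$ is a complete interpolating sequence. Its constant depends only on $A$ and $h$.
\end{thm}

The proof takes up the rest of this section. Three auxiliary statements, Lemmas \ref{green}, \ref{potapov} and \ref{move}, are postponed to Section \ref{sec7}.

Let $\cD_n$ be the set of dyadic arcs of the unit circle $\T$ of generations $0,\dots,n$, and let $|Q|$ denote normalized length. An array $X=(X_Q)_{Q\in\cD_n}$ of non-negative numbers is \emph{admissible} if $X_{Q'}+X_{Q''}\le2X_Q$ whenever $Q',Q''$ are the halves of $Q$.

We need a sparse family of arcs that detects large values of $X$. The usual stopping times do not serve, because they are not stable under small changes of $X$. We replace them by a rule that may take arbitrarily long to decide a borderline case, in the manner of an arbiter circuit \cite{lam}.

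\begin{lem}\label{select}
To every admissible $X$ one can assign a family $\cA(X)\subset\cD_n$ such that
\begin{enumerate}
\item for each $Q$ the set $\{X: Q\in\cA(X)\}$ is open,
\item $\sum_{Q\in\cA(X),\,Q\subset R}|Q|\le5|R|$ for all $R\in\cD_n$,
\item if $X_Q\le1$ for all $Q\in\cA(X)$, then $X_Q<2^{12}$ for all $Q\in\cD_n$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose continuous functions $\alpha,\beta:[0,\infty)\to[0,1]$ with $\beta=1$ on $[0,4]$, $\beta=0$ on $[8,\infty)$, $\alpha=0$ on $[0,16]$ and $\alpha=1$ on $[32,\infty)$. Put $d(s)=\dist(s,8\Z)$ and
\[
v(s,x):=\min\{1,\ d(s)+\alpha(x),\ d(s-4)+\beta(x)\}.
\]
Define $s_\T=0$, and $s_{Q'}=s_Q+v(s_Q,X_Q)$ for either half $Q'$ of $Q$. Let $\cA(X)$ consist of $\T$ and of all $Q$ with $s_Q\in W:=(1,3)+8\Z$. Since $s_Q$ is a continuous function of $X$, (i) holds.

Along a branch $\T=Q_0\supset Q_1\supset\dots\supset Q_n$ we write $s_k$ and $x_k$ for $s_{Q_k}$ and $X_{Q_k}$. Note that $0\le s_{k+1}-s_k\le1$ and $x_{k+1}\le2x_k$.

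(ii) On $W$ we have $v=1$, so each component of $W$ is visited at most twice. To get from one component to the next, the sequence must pass a point $8m+4$ and later the point $8m+8$. If $s_i\le8m+4<s_{i+1}$, then $v(s_i,x_i)>d(s_i-4)$, so $\beta(x_i)>0$ and $x_i<8$. In the same way $s_i\le8m+8<s_{i+1}$ forces $x_i>16$.

Hence the part of a branch starting at $R$ visits $W$ at most $2(1+U)$ times, where $U$ is the number of upcrossings of $[8,16]$ by $(x_k)$ on that part. Along a uniformly chosen branch through $R$, $(x_k)$ is a non-negative supermartingale. Doob's upcrossing inequality \cite{wil} shows that the mean of $U$ is at most $8/(16-8)=1$. The arcs $Q\subset R$ with $s_Q\in W$ therefore have total length at most $4|R|$. Adding $\T$ gives (ii).

(iii) Assume $X_Q\le1$ on $\cA(X)$ and fix a branch. We claim that
\begin{equation}\label{third}
d(s_k-4)+\beta(x_k)\ge1\qquad\text{for all }k.
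\end{equation}
Suppose that $k$ is the first index for which this fails. Then $s_k\in(8m+3,8m+5)$ for some $m\ge0$. Let $j<k$ be the last index with $s_j<8m+3$. Then $s_j\ge8m+2$, so $Q_j\in\cA(X)$ and $x_j\le1$. For $j\le i<k$ we have $d(s_i)\ge2$ and (\ref{third}) holds, so $s_{i+1}=s_i+1$. It follows that $k-j\le2$. But then $x_k\le4$ and $\beta(x_k)=1$, a contradiction.

Now suppose $x_k\ge2^{12}$. Since $x_0\le1$, we have $k\ge12$, and $x_i\ge32$ for $k-7\le i\le k$. By (\ref{third}) the eight numbers $s_{k-7},\dots,s_k$ increase in steps of $1$, so one of them lies in $W$. The corresponding $x_i$ is at most $1$, which is absurd.
\end{proof}

In the next two lemmas we assume that
\begin{equation}\label{hyp}
H\in H^\infty_N,\qquad\|H\|_\infty\le2,\qquad|Hv|\ge3\varepsilon|v|\ \text{ a.e.\ on the boundary for all }v\in\C^N,
\end{equation}
with $0<\varepsilon\le\frac13$. The statements are conformally invariant, and we prove them in $\D$.

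\begin{lem}\label{fixed}
There is a scalar $g\in H^\infty$ with $\|g\|_\infty\le\varepsilon$ such that $\det(H-gI)$ is the product of an invertible element of $H^\infty$ and a Blaschke product $b_Z$ with $\cC(Z)\le C(N,\varepsilon)$.
\end{lem}
\begin{proof}
The ball $\mathcal G=\{g\in H^\infty:\|g\|_\infty\le\varepsilon\}$ is convex, and compact in the topology of locally uniform convergence. For $g\in\mathcal G$ let $f_g=3^{-N}\det(H-gI)$. Then $\|f_g\|_\infty\le1$, and $f_g\not\equiv0$ by (\ref{hyp}).

For any $f\not\equiv0$ with $\|f\|_\infty\le1$ the canonical factorization gives
\begin{equation}\label{riesz}
-\log|f(z)|=\sum_{f(\zeta)=0}\log\frac1{\rho(z,\zeta)}+\int_\T\frac{1-|z|^2}{|1-\bar\zeta z|^2}\,d\sigma(\zeta)
\end{equation}
with a finite measure $\sigma\ge0$. Define a measure on $\overline\D$ by $\mu_f=\sum_{f(\zeta)=0}(1-|\zeta|^2)\delta_\zeta+2\sigma$. From $2\log(1/\rho)\ge1-\rho^2$ we get
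\begin{equation}\label{lower}
-\log|f(z)|\ge\frac12\int_{\overline\D}\frac{1-|z|^2}{|1-\bar\zeta z|^2}\,d\mu_f(\zeta).
\end{equation}
It suffices to find $g\in\mathcal G$ such that $\mu_{f_g}$ is a Carleson measure on $\overline\D$ of norm at most $C(N,\varepsilon)$. Indeed, (a) then bounds $\cC(Z)$, and $\sigma$ has a bounded density, so $f_g/b_Z$ is invertible.

Fix $n$. Take a smooth non-negative partition of unity $\{\chi_Q\}$ on $\T$, indexed by the arcs of generation $n$, with $\chi_Q$ supported in the concentric arc $3Q$. For larger arcs put $\chi_Q=\chi_{Q'}+\chi_{Q''}$. Let $\psi$ be smooth and non-increasing, with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$. Set $u_\T=1$ and
\[
u_Q(r\zeta)=\psi\big((1-r)/|Q|\big)\chi_Q(\zeta),\qquad0\le r\le1,\ \zeta\in\T,\ Q\ne\T.
\]
These functions are smooth on $\overline\D$ and satisfy $u_{Q'}+u_{Q''}\le u_Q$. Let $z_Q=(1-|Q|)\zeta_Q$, where $\zeta_Q$ is the midpoint of $Q$; in particular $z_\T=0$. By (\ref{lower}) there is an absolute constant $c_0>0$ with
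\begin{equation}\label{lower2}
-\log|f(z_Q)|\ge\frac{c_0}{|Q|}\int u_Q\,d\mu_f .
\end{equation}

The points $z_Q$ are separated with respect to $\rho$. By (a) and (b) there is thus an absolute constant $M_0\ge1$ with the following property: for each family $\cA$ as in Lemma \ref{select}(ii), all data of modulus at most $\varepsilon/M_0$ on $\{z_Q:Q\in\cA\}$ can be interpolated by a function in $\mathcal G$.

Up to sign, $a\mapsto\det(H(z_Q)-aI)$ is a monic polynomial of degree $N$. Hence we can fix numbers $a_Q$ with
\[
|a_Q|=\varepsilon/M_0,\qquad|\det(H(z_Q)-a_QI)|\ge(\varepsilon/M_0)^N .
\]
Put $L=c_0^{-1}N\log(3M_0/\varepsilon)$ and
\[
X_Q(g):=\frac1{L|Q|}\int u_Q\,d\mu_{f_g}.
\]
The array $X(g)$ is admissible, and it depends continuously on $g$ by Lemma \ref{green}. By (\ref{lower2}),
\begin{equation}\label{kick}
g(z_Q)=a_Q\quad\Longrightarrow\quad X_Q(g)\le1 .
\end{equation}

Consider the set-valued map
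\[
\Phi(g):=\{g'\in\mathcal G:\ g'(z_Q)=a_Q\text{ for all }Q\in\cA(X(g))\}.
\]
Its values are convex and non-empty. Its graph is closed: let $g_j\to g$, $g_j'\to g'$ and $g'_j\in\Phi(g_j)$. By Lemma \ref{select}(i), each $Q\in\cA(X(g))$ belongs to $\cA(X(g_j))$ for large $j$, and so $g'(z_Q)=a_Q$. The Kakutani-Fan fixed point theorem \cite{fan} now provides $g_n\in\Phi(g_n)$. From (\ref{kick}) and Lemma \ref{select}(iii) we obtain
\[
\int u_Q\,d\mu_{f_{g_n}}\le2^{12}L|Q|,\qquad Q\in\cD_n.
\]

Let $g$ be a limit point of $\{g_n\}$, and fix a dyadic arc $Q\ne\T$. Take a smooth $w$ with $0\le w\le1$ that equals $1$ on the box $\{r\zeta:\zeta\in Q,\ 1-r\le|Q|/4\}$ and is supported in $\{r\zeta:\zeta\in3Q,\ 1-r\le|Q|/2\}$. For large $n$, $w$ is majorized by a sum of at most seven functions $u_R$ with $|R|=|Q|$. Lemma \ref{green} then gives $\int w\,d\mu_{f_g}\le7\cdot2^{12}L|Q|$, and likewise $\mu_{f_g}(\overline\D)\le2^{12}L$. This is the required Carleson estimate.
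\end{proof}

The clusters now have bounded size, and it remains to pull them apart. For $N=1$ this step is close to an argument of Marshall and Stray \cite{ms}.

\begin{lem}\label{separate}
Let $\cC(Z_0)\le C_0$. There is $\tilde H\in H^\infty_N$ with $\|\tilde H-H\|_\infty\le2\varepsilon$ and $\tilde H=VO$, where $O$ is invertible in $H^\infty_N$, $V$ is inner, and $\det V=b_M$. Here $\cC(M)\le C$, $M$ is $\delta$-separated, and $\rho(M,Z_0)\ge\delta$. The constants $C,\delta>0$ depend only on $N,\varepsilon,C_0$.
\end{lem}
\begin{proof}
Take $g$ and $Z$ from Lemma \ref{fixed}, and split $Z$ into $\frac12$-separated sequences $Z_1,\dots,Z_p$ according to (a). By Lemma \ref{potapov}, $H-gI=V_1\cdots V_pO_1$, where the $V_k$ are inner, $\det V_k=b_{Z_k}$, and $O_1$ is invertible with $\|O_1\|_\infty\le3$.

Let $0<\eta\le\frac1{10}$. Every pseudo-hyperbolic disc of radius $\frac12$ contains a bounded number of points of $Z\cup Z_0$. Comparing areas, we can therefore choose successively points $w(\zeta)$, $\zeta\in Z$, with $\rho(\zeta,w(\zeta))\le\eta$, whose distances from each other and from $Z_0$ are at least some $\delta=\delta(\eta)>0$. The sequences $W_k=w(Z_k)$ are $\frac14$-separated, and $\cC(W_k)$ is bounded independently of $\eta$. By (b) and the Schwarz lemma there are $G_k\in H^\infty_N$ with
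\[
G_k(w(\zeta))=V_k(w(\zeta))-V_k(\zeta)\quad(\zeta\in Z_k),\qquad\|G_k\|_\infty=O(\eta).
\]

Then $d_k=\det(V_k-G_k)$ vanishes on $W_k$, and $\|d_k-b_{Z_k}\|_\infty=O(\eta)$. The discs $\{\rho(z,\zeta)<\frac15\}$, $\zeta\in Z_k$, are disjoint, and $|b_{Z_k}|\ge c>0$ outside them. For small $\eta$ we thus have $|d_k|\ge c/2$ outside the discs. By Rouch\'e's theorem $w(\zeta)$ is the only zero of $d_k$ in the disc around $\zeta$, and it is simple. The minimum principle shows that $|d_k/b_{W_k}|\ge c/2$ throughout $\D$.

Put $\tilde H=(V_1-G_1)\cdots(V_p-G_p)O_1$ and $M=\bigcup W_k$, with $\eta$ so small that $\|\tilde H-(H-gI)\|_\infty\le\varepsilon$. Then $\det\tilde H$ is $b_M$ times an invertible function, and Lemma \ref{potapov} gives the factorization.
\end{proof}

We return to $K_\Theta$. The subspace $Y$ in the following lemma will account for the frequencies in the lower half-plane, in the spirit of Minkin's reflection \cite{min}.

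\begin{lem}\label{angle}
Let $B\in H^\infty_N$ and the scalar function $b$ be inner, and put $Y=\Theta\bar bH^2\ominus\Theta H^2$. Assume that $\cC(Z_0)\le C_0$ and
\begin{equation}\label{below}
\|x\|+\|y\|\le A_1\|P(x+y)\|,\qquad x\in K_B,\ y\in Y.
\end{equation}
Then there are $V$ and $M$ as in Lemma \ref{separate} and $r'<1$ such that $|\Theta|\le r'$ on $M$, and $(x,y)\mapsto P(x+y)$ is an isomorphism of $K_{BV}\oplus Y$ onto $K_\Theta$. All constants depend only on $N,A_1,C_0$.
\end{lem}
\begin{proof}
We have
\[
BH^2_-=K_B\oplus H^2_-,\qquad\Theta\bar bH^2=Y\oplus\Theta H^2,\qquad\ker P=H^2_-\oplus\Theta H^2 .
\]
Let $\xi=x+u\in BH^2_-$ and $\eta=y+w\in\Theta\bar bH^2$ be decomposed accordingly. Then $P(\xi+\eta)=P(x+y)$, so $\|x\|+\|y\|\le A_1\|\xi+\eta\|$. Hence $\|w\|\le\|u+w\|\le(1+A_1)\|\xi+\eta\|$, and $\|\eta\|\le(1+2A_1)\|\xi+\eta\|$.

Multiplying by $B^*$, we see that the unitary-valued function $\varphi=\Theta\bar bB^*$ satisfies $\|P_+(\varphi h)\|\ge\|h\|/(1+2A_1)$ for $h\in H^2$. By (c) there is $H\in H^\infty_N$ with $\|\varphi-H\|_\infty\le r$, where $r=r(A_1)<1$. Condition (\ref{hyp}) holds with $\varepsilon=(1-r)/3$. Lemma \ref{separate} yields $\tilde H=VO$ with
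\[
\|\Theta I-bB\tilde H\|_\infty=\|\varphi-\tilde H\|_\infty\le r':=(2+r)/3<1 .
\]
At a point $\mu\in M$ the matrix $\tilde H(\mu)$ is singular, and therefore $|\Theta(\mu)|\le r'$.

Next, $T_{\varphi^*V}T_O=T_{\varphi^*\tilde H}$ differs from the identity by at most $r'$ in norm, while $T_O$ is invertible and $\|T_O\|\le2$. So $T_{\varphi^*V}$ and its adjoint $T_{V^*\varphi}$ have inverses of norm at most $2/(1-r')$. The latter statement means that $L^2$ is the direct sum of $H^2_-$ and $V^*\varphi H^2$. After multiplication by $BV$ we get the direct sum
\[
L^2=BVH^2_-\dotplus\Theta\bar bH^2=(K_{BV}\oplus H^2_-)\dotplus(Y\oplus\Theta H^2),
\]
whose projections are bounded in terms of $r'$.

Applying $P$ shows that $(x,y)\mapsto P(x+y)$ is onto. For given $x\in K_{BV}$ and $y\in Y$ we can write $P(x+y)=(x+u)+(y+w)$ with $u\in H^2_-$ and $w\in\Theta H^2$. This bounds $\|x\|+\|y\|$ by a multiple of $\|P(x+y)\|$.
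\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Multiplication by $e^{ht}$ is an automorphism of $L^2(-\pi,\pi)$, so we may assume $h=0$. All constants below depend only on $A$, and $N=1$.

We first clear a strip around $\R$. The lower Riesz bound for two exponentials shows that $\Lambda$ is $d$-separated in the Euclidean sense, with $0<d\le1$. Let $\varepsilon=d/8$ and
\[
\Lambda_0=\Lambda\cap\{|\Im z|<\varepsilon\},\qquad\Lambda_1=\Lambda\setminus\Lambda_0,\qquad\Lambda'=(\Lambda_0+2i\varepsilon)\cup\Lambda_1 .
\]
By Lemma \ref{move}, $\Lambda'$ is interpolating. Its parts $\Lambda_\pm$ in the two half-planes lie in $\{|\Im z|\ge\varepsilon\}$.

Let $\Theta=e^{2\pi iz}$. The map $F\mapsto e^{i\pi z}F$ is an isometry of $PW$ onto $K_\Theta$. For $\Im\lambda<0$ put $\kappa_\lambda=\overline{\kappa_{\bar\lambda}}\in H^2_-$. Evaluation of $F$ at $\lambda$ is represented in $K_\Theta$ by a multiple of $P\kappa_\lambda$ if $\Im\lambda>0$, and of $P(\Theta\kappa_\lambda)$ if $\Im\lambda<0$. These vectors have squared norm $1-e^{-4\pi|\Im\lambda|}$. Hence
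\begin{equation}\label{family}
\{P\kappa_\lambda\}_{\lambda\in\Lambda_+}\cup\{P(\Theta\kappa_\lambda)\}_{\lambda\in\Lambda_-}
\end{equation}
satisfies the Riesz inequalities.

By Lemma \ref{kernels}, $\{\kappa_\lambda\}_{\lambda\in\Lambda_+}$ is a Riesz sequence. In particular $\Lambda_+$ is separated with respect to $\rho$, $\cC(\Lambda_+)$ is bounded, and these kernels span $K_B$ for $B=b_{\Lambda_+}$. The conjugation $f\mapsto\Theta\bar f$ commutes with $P$ and sends $\Theta\kappa_\lambda$ to $\kappa_{\bar\lambda}$. So in the same way $\{\Theta\kappa_\lambda\}_{\lambda\in\Lambda_-}$ is a Riesz basis of $\Theta\overline{K_b}=\Theta\bar bH^2\ominus\Theta H^2=Y$, where $b$ is the Blaschke product with zeros $\bar\lambda$, $\lambda\in\Lambda_-$. The lower Riesz bound for (\ref{family}) now gives (\ref{below}).

Apply Lemma \ref{angle} with $Z_0=\Lambda_+\cup(\Lambda_0\cap\C_+)$. Here $\cC(Z_0)$ is bounded, because $\Lambda_0$ is separated and lies in a strip. We obtain a sequence $M$ with $\Im\mu\ge h_0:=\frac1{2\pi}\log\frac1{r'}>0$ for $\mu\in M$. By (b), $\{\kappa_\lambda\}_{\lambda\in\Lambda_+\cup M}$ is a Riesz basis of $K_{Bb_M}$. The isomorphism of Lemma \ref{angle} maps this basis, together with the basis of $Y$, to a Riesz basis of $K_\Theta$. Thus $\Lambda'\cup M$ is a complete interpolating sequence.

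Finally we move $\Lambda_0$ back. For $\mu\in M$ and $\lambda\in Z_0$ we have $|\mu-\lambda|=\rho(\mu,\lambda)|\mu-\bar\lambda|\ge\delta h_0$, and $|\mu-\lambda|\ge h_0$ if $\Im\lambda\le0$. So $\Lambda_1\cup M$ stays at a positive distance from $\Lambda_0\cup(\Lambda_0+2i\varepsilon)$. By Lemma \ref{move}, $\Lambda\cup M$ is a complete interpolating sequence.
\end{proof}

Subsequences of Riesz bases are Riesz sequences, so we have a description of all interpolating sequences.

\begin{cor}
A sequence $\Lambda\subset\C$ is interpolating for $PW$ if and only if it is contained in a sequence satisfying conditions {\rm(i)--(iii)} of Theorem \ref{pavlov}.
\end{cor}

\section{Vector exponentials and Vandermonde matrices}\label{sec4}

The lemmas of the previous section were stated for matrices with the following theorem in view.

\begin{thm}\label{model}
Let $\Theta$ be a non-constant scalar inner function. Let $\{k(\lambda_n,v_n)\}$ be a Riesz sequence with constant $A$ in the $\C^N$-valued space $K_\Theta$, and assume $|\Theta(\lambda_n)|\le r<1$. Then this sequence can be completed, by further vectors $k(\mu,v_\mu)$, to a Riesz basis of $K_\Theta$ whose constant depends only on $N,A,r$.
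\end{thm}
\begin{proof}
Let $\Lambda=\{\lambda_n\}$. By Lemma \ref{kernels} the vectors $\kappa_{\lambda_n}v_n$ form a Riesz sequence, and $\cC(\Lambda)\le NA$. Their orthogonal complement in $H^2$ is shift invariant and contains $b_\Lambda H^2$. By the Beurling-Lax theorem their span is $K_B$ for an inner $B\in H^\infty_N$. Since $|\Theta(\lambda_n)|\le r$, inequality (\ref{below}) holds with $b=1$ and $Y=\{0\}$. Lemma \ref{angle} with $Z_0=\Lambda$ gives $V$ and $M$ such that $P:K_{BV}\to K_\Theta$ is an isomorphism and $|\Theta|\le r'$ on $M$. It remains to extend $\{\kappa_{\lambda_n}v_n\}$ to a Riesz basis of $K_{BV}$ by kernels at the points of $M$.

The operator $T=T_{\overline{b_M}}$ multiplies $\kappa_{\lambda_n}v_n$ by $\overline{b_M(\lambda_n)}$. By (b) it is therefore bounded below on $K_B$. It annihilates $\kappa_\mu w$ for all $\mu\in M$ and $w\in\C^N$. In particular no such vector with $w\ne0$ lies in $K_B$, which means that $B(\mu)$ is invertible.

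As $\mu$ is a simple zero of $\det V$, the kernel of $V(\mu)^*$ is one-dimensional. Choose a unit vector $v_\mu$ such that $B(\mu)^*v_\mu$ spans it. Then $\kappa_\mu v_\mu\in K_{BV}$, and these vectors form a Riesz sequence, by (b) applied to each component. For $x\in K_B$ and $x'$ in their span,
\[
c\|x\|\le\|Tx\|=\|T(x+x')\|\le\|x+x'\|.
\]
Hence the union of the two families is a Riesz sequence.

Let $f\in K_{BV}$ be orthogonal to this union. Then $f=Bf_1$ with $f_1\in K_V$, and $f_1(\mu)$ lies in the range of $V(\mu)$ for each $\mu\in M$. So $(\operatorname{adj}V)f_1$ vanishes on $M$, and $V^{-1}f_1=(\operatorname{adj}V)f_1/b_M$ belongs to $H^2$. Thus $f_1\in VH^2\cap K_V=\{0\}$.
\end{proof}

The initial sequence is allowed to be empty. In that case the statement reduces to Nikolskii's question on the existence of Riesz bases of kernels in $K_\Theta$, see \cite{nik}.

For $\Theta=e^{iaz}$ the vectors $k(\lambda,v)$ are Fourier transforms of normalized vector exponentials on $(0,a)$, as studied in control theory \cite{ai}. After a vertical shift of the frequencies we obtain:

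\begin{cor}\label{vector}
If the functions $e^{i\lambda_nt}v_n$ form an unconditional basic sequence in $L^2(0,a;\C^N)$ and $\inf\Im\lambda_n>-\infty$, then they are part of an unconditional basis of functions of the same form.
\end{cor}

Because the constants are uniform, the theorem has content in finite dimensions as well. By a \emph{normalized Vandermonde matrix} we mean one whose columns are the vectors $(1,\lambda,\dots,\lambda^{n-1})$ divided by their lengths.

\begin{cor}
Let $m\le n$. An $n\times m$ normalized Vandermonde matrix with nodes in $\overline\D$ and condition number at most $\varkappa$ is a submatrix of an $n\times n$ normalized Vandermonde matrix with condition number at most $C(\varkappa)$, independently of $m$ and $n$.
\end{cor}
\begin{proof}
Let $n\ge2$ and $t=1-1/n$. Replacing each node $\lambda$ by $t\lambda$ multiplies the columns by $\operatorname{diag}(1,t,\dots,t^{n-1})$, whose entries lie in $[1/e,1]$. The new columns are kernels of $K_{z^n}$ at points where $|z^n|\le1/e$. Apply Theorem \ref{model} and divide all nodes by $t$.
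\end{proof}

\section{A counterexample for three intervals}\label{sec5}

Finite unions of intervals have Riesz bases of exponentials \cite{kn}, but Theorem \ref{main} does not carry over to them. The reason is that an exponential with a large imaginary part is concentrated near an end of the convex hull, whereas a defect can sit at inner endpoints. In this section we write $e_\lambda(t)=e^{2\pi i\lambda t}$.

\begin{thm}\label{three}
Let $L\in\Z+\frac12$ be sufficiently large and $S=[0,1]\cup[L,L+1]\cup[2L,2L+1]$. There is $\Lambda\subset\R$ such that $\{e_\lambda\}_{\lambda\in\Lambda}$ is a Riesz sequence in $L^2(S)$, while $\{e_\lambda\}_{\lambda\in\Lambda\cup M}$ is not an unconditional basis of $L^2(S)$ for any $M\subset\C$.
\end{thm}
\begin{proof}
Consider the Blaschke product with zeros $4^ki$, $k\ge1$:
\[
\theta(x)=\prod_{k\ge1}\frac{1+ix/4^k}{1-ix/4^k}=e^{i\phi(x)},\qquad\phi'(x)=\sum_{k\ge1}\frac{2\cdot4^k}{x^2+16^k}.
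\]
We have $0<\phi'\le\frac23$, and $\phi'(x)\to0$ as $|x|\to\infty$. Put
\[
\Gamma=\{x\in\R:e^{2\pi ix}=\theta(x)\},\qquad\Lambda=\Gamma+\Big\{0,\frac1{3L},\frac2{3L}\Big\}.
\]
The gaps of $\Gamma$ exceed $1$ and tend to $1$ at infinity.

\emph{The Riesz property.} The Gram matrix of $\{e_\gamma\}_{\gamma\in\Gamma}$ in $L^2(0,1)$ agrees off the diagonal with the positive semidefinite kernel
\[
\frac{\theta(\gamma)\overline{\theta(\gamma')}-1}{2\pi i(\gamma-\gamma')},
\]
whose diagonal entries are $\phi'(\gamma)/2\pi<\frac12$. So this system has lower Riesz bound $\frac12$. It has an absolute upper bound because $\Gamma$ is separated.

Let $\omega=e^{2\pi i/3}$. For $j=0,1,2$ and $0\le t\le1$,
\[
\sum_{\gamma,l}c_{\gamma l}\,e_{\gamma+l/(3L)}(jL+t)=\sum_{l=0}^2\omega^{jl}e^{2\pi ilt/(3L)}\sum_\gamma c_{\gamma l}\,e^{2\pi i\gamma jL}e_\gamma(t).
\]
Replacing $e^{2\pi ilt/(3L)}$ by $1$ changes the synthesis operator by $O(1/L)$ in norm. The modified operator is bounded below by $\sqrt{3/2}$, since $(\omega^{jl})/\sqrt3$ is unitary. Hence $\{e_\lambda\}_{\lambda\in\Lambda}$ is a Riesz sequence in $L^2(S)$ for large $L$. If $\Gamma$ is replaced by $\Z+\tau$, the modified operator is $\sqrt3$ times a unitary one, and we get a Riesz basis of $L^2(S)$ for every $\tau\in\R$.

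\emph{Functions that $\Lambda$ does not detect.} Let $(m_1,m_2,m_3,m_4)=(\frac12-L,\,0,\,1,\,L+\frac12)$, which are integers. Choose $c\in\C^4$ with $|c|=1$ and $\sum_jc_je^{2\pi im_jl/(3L)}=0$ for $l=0,1,2$. Then
\[
p(x):=\sum_{j=1}^4c_j\big(e^{2\pi ix}/\theta(x)\big)^{m_j}
\]
tends to $0$ along $\Lambda$. The functions $g_k(x)=\pi^{-1/2}2^k/(x+4^ki)$ have norm $1$ in $L^2(\R)$ and tend to $0$ uniformly, and the sums $\sum_\Lambda|g_k(\lambda)|^2$ are bounded. Therefore $F_k(x)=g_k(x)e^{2\pi iLx}p(x)$ satisfies $\sum_\Lambda|F_k(\lambda)|^2\to0$.

The function $F_k$ is the sum of the terms $c_je^{2\pi i(L+m_j)x}G_{jk}(x)$ with $G_{jk}=g_k\theta^{-m_j}$, and $\|G_{jk}'\|_{L^2}\to0$ as $k\to\infty$. Cutting the spectrum of $G_{jk}$ down to $[-\frac14,\frac14]$ thus causes an error that tends to $0$ in $L^2$ together with its derivative. Such an error also tends to $0$ uniformly and in $l^2(\Lambda)$. Moreover $G_{2k}=g_k\in H^2$ has non-negative spectrum, and $G_{3k}=g_k\bar\theta\in H^2_-$ has non-positive spectrum. After cutting, $F_k$ becomes $\int f_k(t)e_x(t)\,dt$, where $f_k$ is supported in
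\[
[\tfrac14,\tfrac34]\cup[L,L+\tfrac14]\cup[L+\tfrac34,L+1]\cup[2L+\tfrac14,2L+\tfrac34]\subset S
\]
and
\begin{equation}\label{fk}
\|f_k\|\to1,\qquad f_k\to0\text{ weakly},\qquad\sum_{\lambda\in\Lambda}\Big|\int f_ke_\lambda\Big|^2\to0 .
\end{equation}

\emph{No completion exists.} Suppose that the normalized exponentials with frequencies in $\Lambda\cup M$ form a Riesz basis of $L^2(S)$, where $M\cap\Lambda=\emptyset$. We claim that each strip $\{|\Im z|\le R\}$ contains only finitely many points of $M$.

Otherwise, as $M$ is separated, there are $\mu_j\in M$ with $|\Re\mu_j|\to\infty$ and $\Im\mu_j\to\eta$, such that $\Gamma-\Re\mu_j$ converges locally to some $\Z+\tau$. The limit of $\Lambda-\Re\mu_j$ gives a basis of $L^2(S)$, so finite combinations of its exponentials approximate $e_{i\eta}$. Hence the distance from $e_{\mu_j}$ to the span of $\{e_\lambda\}_{\lambda\in\Lambda}$ tends to $0$. This contradicts the lower Riesz bound.

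Each of the four pieces of $f_k$ can be moved into $[0,1]$ by a shift of at least $\frac14$ to the left. For $\Im\mu>R$ this increases the modulus of its integral against $e_\mu$ by a factor of at least $e^{\pi R/2}$. For $\Im\mu<-R$ we shift to the right, into $[2L,2L+1]$. The Bessel inequality for the shifted pieces gives
\[
\sum_{\mu\in M,\ |\Im\mu|>R}\Big|\int f_ke_\mu\Big|^2\big/\|e_\mu\|^2_{L^2(S)}\le Ce^{-\pi R}
\]
with $C$ independent of $k$ and $R$. By (\ref{fk}), the contributions of $\Lambda$ and of the finitely many other points of $M$ tend to $0$ as $k\to\infty$. For large $R$ this contradicts the lower frame bound of the basis.
\end{proof}

By Corollary \ref{vector}, the same system can be completed if the new exponentials may carry different constant factors on the three intervals.

\section{Summary and open questions}

Theorem \ref{main} identifies the interpolating sequences for $PW$ with the subsequences of complete interpolating sequences. Theorem \ref{seip} shows that unbounded imaginary parts are needed even for real $\Lambda$, and Theorem \ref{three} shows that the result depends on the geometry of the interval. The proof is not constructive, since the new frequencies come from a fixed point.

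We do not know whether the condition $\sup|\Theta(\lambda_n)|<1$ can be removed from Theorem \ref{model}. For exponentials it is achieved by vertical shifts, which are not available in a general model space. We have also not settled the case of two intervals, or the analogue of Theorem \ref{main} for the $L^p$ Paley-Wiener spaces of \cite{ls}. Finally, it would be desirable to recognize the real interpolating sequences that have a real completion, for instance in terms of the parameters of \cite{sem}.

\section{Lemmas}\label{sec7}

Here we supply the three statements that were used in Section \ref{sec3}.

\begin{lem}\label{green}
Let $\|f_j\|_\infty\le1$ and $f_j\to f\not\equiv0$ locally uniformly in $\D$. Then $\int u\,d\mu_{f_j}\to\int u\,d\mu_f$ for every $u\in C^\infty(\overline\D)$.
\end{lem}
\begin{proof}
Put $U=(1-|z|^2)u$, and let $dS$ be area measure. Green's formula gives
\[
U(\zeta)=\frac1{2\pi}\int_\D\log\rho(z,\zeta)\,\Delta U(z)\,dS(z).
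\]
Dividing by $1-|\zeta|^2$ and letting $\zeta$ tend radially to $\T$, we get
\[
2u(\zeta)=-\frac1{2\pi}\int_\D\frac{1-|z|^2}{|1-\bar\zeta z|^2}\,\Delta U(z)\,dS(z),\qquad\zeta\in\T.
\]
Together with (\ref{riesz}) this yields $\int u\,d\mu_f=\frac1{2\pi}\int_\D\log|f|\,\Delta U\,dS$. So it suffices to show that $\log|f_j|\to\log|f|$ in $L^1(dS)$.

On compact subsets of $\D$ this follows from Hurwitz's theorem. The circular means of $-\log|f_j|\ge0$ decrease with the radius, and they are bounded in $j$ on any circle on which $f$ has no zeros. Hence the integrals over $\{r<|z|<1\}$ are $O(1-r)$, uniformly for large $j$.
\end{proof}

The next lemma is Potapov's classical extraction of elementary factors.

\begin{lem}\label{potapov}
Let $H\in H^\infty_N$ and $\det H=b_Zf$ with $f\in H^\infty$, $f\not\equiv0$. Then $H=VH_1$, where $V$ is inner, $\det V=b_Z$, and $H_1\in H^\infty_N$ has the same norm as $H$. If $f$ is invertible, so is $H_1$.
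\end{lem}
\begin{proof}
We work in $\D$. Let $Z=\{z_j\}$, and let $b_j$ be the Blaschke factor for $z_j$, normalized by $b_j(0)\ge0$. Put $H^{(0)}=H$. Given $H^{(j-1)}$, let $\Pi_j$ be the orthogonal projection onto a line orthogonal to the range of the singular matrix $H^{(j-1)}(z_j)$. Set $\beta_j=I-\Pi_j+b_j\Pi_j$. Then $H^{(j)}=\beta_j^{-1}H^{(j-1)}$ is analytic and has the same norm as $H$.

Since $\sum|1-b_j|$ converges locally uniformly, $V=\beta_1\beta_2\cdots$ is a contractive analytic function with determinant $b_Z$, and hence inner. For $H_1$ take a limit point of $\{H^{(j)}\}$. As $\det H_1=f$, the last assertion follows from Cramer's rule.
\end{proof}

\begin{lem}\label{move}
Let $0<d\le1$ and $y\in[-1,1]$. Let $\Gamma_0\subset\{|\Im z|\le1\}$ be $d$-separated in the Euclidean sense, and let $\Gamma_1$ have distance at least $d$ from $E=\Gamma_0\cup(\Gamma_0+iy)$. If $\Gamma_0\cup\Gamma_1$ is a (complete) interpolating sequence with constant $A$, then so is $(\Gamma_0+iy)\cup\Gamma_1$, with a constant depending only on $A$ and $d$.
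\end{lem}
\begin{proof}
The product
\[
R(z)=\prod_{\gamma\in\Gamma_0}\frac{z-\gamma-iy}{z-\gamma}\cdot\frac{4i-\gamma}{4i-\gamma-iy}
\]
converges, because its factors are $1+O(|\gamma|^{-2})$. Suppose $\dist(z,E)\ge d/8$, and consider $\sum_\gamma\big|\log|1-iy/(z-\gamma)|\big|$. The terms with $|z-\gamma|\le4$ are bounded in size and number. For the other terms we use
\[
\Big|1-\frac{iy}{z-\gamma}\Big|^2=1+\frac{y^2-2y\Im(z-\gamma)}{|z-\gamma|^2}.
\]
They are thus at most a constant times $s/(s^2+|\Re(z-\gamma)|^2)$, where $s=1+|\Im z|$, and their sum is bounded in terms of $d$. Consequently
\begin{equation}\label{Rbound}
C^{-1}\le|R(z)|\le C\qquad\text{if }\dist(z,E)\ge d/8 .
\end{equation}

Let $\mathcal I(\Gamma)$ be the space of $F\in PW$ that vanish on $\Gamma$. For $F\in\mathcal I(\Gamma_0)$ the function $RF$ is entire and vanishes on $\Gamma_0+iy$. Each component of $\{\dist(z,E)<d/8\}$ consists of at most two discs, so (\ref{Rbound}) and the maximum principle show that $RF$ has exponential type at most $\pi$. On the line $\Im z=3$, which carries an equivalent norm for $PW$, $|RF|$ is comparable to $|F|$. The same reasoning applies to $1/R$. Hence multiplication by $R$ is an isomorphism of $\mathcal I(\Gamma_0)$ onto $\mathcal I(\Gamma_0+iy)$.

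By hypothesis, the map (\ref{restr}) for $\Gamma_1$ sends $\mathcal I(\Gamma_0)$ onto $l^2(\Gamma_1)$, bijectively in the complete case. By (\ref{Rbound}) the same is true for $\mathcal I(\Gamma_0+iy)$. Also $\Gamma_0+iy$ is interpolating, since translation by $iy$ is an automorphism of $PW$. We can therefore interpolate first on $\Gamma_0+iy$ and then correct the values on $\Gamma_1$. In the complete case the solution is unique.
\end{proof}

\end{document}
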